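\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\A{\mathbb A}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\O{\mathcal O}\def\M{\mathcal M}\def\U{\mathcal U}\def\T{\mathcal T}
\def\rat{\dashrightarrow}\def\ov{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Fibrations on Fano hypersurfaces of higher index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\P^N$ be any smooth complex Fano hypersurface of index
$r\le\sqrt N/(\log N)^4$, with $N$ large. We prove that every rational
fibration of $X$ with uniruled fibers is cut out, fiber by fiber, by a rational
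fibration of $\P^N$, and that its base has dimension at most $r-1$. This bound
is sharp, and was conjectured by Pukhlikov. The proof combines a maximum
principle for arcs with the product formula on a rational curve.
\end{abstract}

\maketitle

\section{Introduction}

A smooth Fano hypersurface of index one and dimension at least three is
birational to no other Mori fiber space. In higher index this is false: if
$X\subset\P^N$ has degree $d$ and index $r=N+1-d$, then a general linear
projection $X\rat\P^s$ has Fano fibers for every $s\le r-1$. One expects
instead that, as long as $r$ is small, $X$ has no fibrations other than those it
inherits from projective space. In this paper we prove that this is the case.

By a \emph{fibration} we mean a dominant rational map to a positive dimensional
projective variety, with irreducible general fiber. Fibers are always understood
to be closed.

\begin{thmA}
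There is an integer $N_0$ with the following property. Let $N\ge N_0$, let
$X\subset\P^N$ be a smooth complex hypersurface of degree $d$ and index
\[
1\le r\le \sqrt N/(\log N)^4,
\]
and let $\phi\colon X\rat S$ be a fibration with uniruled general fiber.
\begin{enumerate}
\item[(i)] The map $\phi$ is the restriction of a fibration
$\Phi\colon\P^N\rat S$ whose general fiber $G$ cuts out on $X$, as a cycle,
exactly the corresponding fiber of $\phi$. Moreover, on a resolution of $G$ the
divisor $K+(d-5r\log^2N)H$ is not pseudo-effective, where $H$ is the hyperplane
class.
\item[(ii)] We have $\dim S\le r-1$.
\end{enumerate}
\end{thmA}

Every rational map on $X$ to a projective space extends to $\P^N$ in many ways.
The content of (i) is that there is an extension whose fibers have no residual
intersection with $X$ and have a very negative canonical class. It follows from
(ii) that the fibers of any Mori fiber space birational to $X$ have dimension at
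least $d-1$. In particular $X$ is not rational, not ruled, and not birational to
a conic bundle.

The study of these questions begins with the theorem of Iskovskikh and Manin on
quartic threefolds \cite{IM}. Birational superrigidity in index one was proved
for general hypersurfaces by Pukhlikov \cite{Pu1} and for all smooth ones by
de Fernex \cite{dF1}; see \cite{Zhu} for complete intersections. De Fernex then
asked what replaces rigidity in higher index \cite[Problem~12]{dF2}. Pukhlikov
showed that on a general hypersurface of index two and large dimension every
rationally connected fibration is a pencil of hyperplane sections, and he
conjectured the bound (ii), for rationally connected fibrations, on all smooth
hypersurfaces of degree above roughly $N/2$ \cite[Conjecture~1]{Pu2}.
Degeneration methods give nonrationality, and exclude conic bundles, in much
wider ranges of degrees, but they apply to very general hypersurfaces
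\cite{Ko1,Ho,BBPZ,Fi}.

Theorem~A establishes Pukhlikov's bound for indices up to nearly $\sqrt N$, with
no generality assumption. It does not reach the full conjectured range, and it
says nothing about Mori fiber spaces over a point. The conjecture also predicts
that $\phi$ is a linear projection when $\dim S=r-1$. This part has to be
amended if $r\ge3$, since for general $X$ the map
$((x_0:x_1),(x_2:\dots:x_r))$ to $\P^1\times\P^{r-2}$ has Fano fibers too.

\medskip

The method of maximal singularities examines one valuation at a time. In higher
index maximal singularities do exist, and there is no evident way of listing
them. We consider instead a general rational curve in a fiber, together with all
the exceptional divisors that it meets. The Noether--Fano inequality says that
the sum of their discrepancies is less than $r$ times the degree of the curve.
As in \cite{ELM,dF1}, we read discrepancies as codimensions of sets of arcs. The
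curve is thus subject to very few conditions in $\P^N$, and we use this freedom
to pass planes through it.

To state the result, set
\[
L=\log N,\qquad \beta=\lceil 2L^2\rceil,\qquad
c=\lfloor N/L^{3/2}\rfloor,\qquad \mu=\lfloor N/L\rfloor .
\]
If $E$ is a prime divisor over $X$, we write $A(E)$ for its log-discrepancy. An
\emph{$E$-arc} is the image in $X$ of an arc meeting $E$ transversally at a
general point (see Definition~\ref{d:arc}).

\begin{thmB}
Let $X$ be as in Theorem~A, and let $Q\colon\P^1\to\P^N$ be a morphism of degree
$h>0$. Suppose we are given finitely many points $v\in\P^1$ and prime divisors
$E_v$ over $X$ such that $\sum A(E_v)\le 2rh$, and that at each $v$ the map $Q$
agrees with an $E_v$-arc modulo the $\beta A(E_v)$-th power of the maximal
ideal. Regard $Q$ as a point over $K=\C(\P^1)$.

Then there is an irreducible family of planes through $Q$, defined over $\ov K$
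and of codimension at most $c$ among such planes, whose union meets $X$ in an
irreducible variety $Z$ with the following property. If $m,m_v\ge0$ are integers
with $\sum m_v=mh$, then the complex forms $g$ of degree $m$ such that
$\ord_{E_v}(g)\ge m_v$ for all $v$ restrict on $Z$ to a $\C$-vector space of
dimension at most one.
\end{thmB}

The main point in the proof is to bound $g$ at each place $v$ in terms of its
order of growth along $Z$, rather than in terms of its degree, over which we
have no control. This is done by comparing the product of the values of $g$ on
two lines through $Q$. The first is general. The second has very high contact
with $X$, in the spirit of Pukhlikov's hypertangent divisors \cite{Pu1}. The
product formula then forces the order of growth to be zero.

\medskip

Sections~2 and~3 contain the projective geometry we need, and Section~4 gives
local equations for sets of arcs. Theorem~B is proved in Section~5, and the two
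parts of Theorem~A in Sections~6 and~7.

We work over $\C$, but all statements hold over any algebraically closed field
of characteristic zero and will be used in this generality. Varieties are
irreducible, and $N$ is always assumed to be large. We write $X=\{f=0\}$ and
$n=N-1$. We denote by $H$ the hyperplane class and any of its pullbacks, and we
omit pullbacks from the notation for sheaves on $X$.

\section{Polar varieties}

In this section and the next, $X\subset\P^N$ is any smooth hypersurface of
degree $N/2\le d\le N+1$, and $r=N+1-d$. Given a projective variety $T$ with a
morphism to $X$ and a subspace $\Lambda\subset\C^{N+1}$ of dimension $k$, the
\emph{polar variety} $T_\Lambda\subset T$ is the zero scheme of $df|_\Lambda$.
The partial derivatives of $f$ have no common zero. Hence, for general
$\Lambda$, the scheme $T_\Lambda$ is empty or of pure codimension $k$, and its
class is $(d-1)^kH^k\cdot[T]$.

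\begin{lem}\label{l:polar}
Let $D$ be a Cartier divisor on $T$. If $\Omega_X^k\otimes\O_T(D)$ has a nonzero
section $\omega$, then $(D-kH)\cdot H^k\cdot[T]$ is the class of an effective
$\Q$-cycle, possibly zero.
\end{lem}

\begin{proof}
Along $T_\Lambda$ the vectors of $\Lambda$ are sections of $T_X(-1)$, so
$\omega(\Lambda)$ is a section of $D-kH$. The pairs $(x,\Lambda)$ with
$x\in T_\Lambda$ form a Grassmann bundle over $T$, on which $\omega(\Lambda)$ is
not identically zero. Thus for general $\Lambda$ it vanishes on no component of
$T_\Lambda$.
\end{proof}

The varieties $T$ to which we apply the lemma come from the minimal model
program.

\begin{lem}\label{l:mmp}
Let $V$ be a smooth projective variety with a generically finite morphism to
$\P^N$, and let $\Delta=xF$, where $F$ is a smooth divisor and
$x\in[0,1)\cap\Q$. Suppose that $K_V+\Delta+aH$ is not pseudo-effective for some
rational $a>1$. Then there is a minimal model program $V\rat V'$ for this
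divisor that ends with a Mori fibration. The transform $H'$ of $H$ is ample on
the fibers, the transform of the system of hyperplanes has base locus of
codimension at least $a$, and the fibers have dimension greater than $a-1$.
\end{lem}

\begin{proof}
Write $aH\sim_\Q\sum a_iH_i$ with $H_i$ general hyperplanes and $0<a_i<1$, and
apply \cite[Corollary~1.3.3]{BCHM}. The pair $(V',\Delta'+\sum a_iH_i')$ is
$\Q$-factorial and klt, so $\bigcap H'_i$ has codimension at least $\sum a_i=a$
by \cite[Theorem~18.22]{K+}. As $H'$ is big, it is ample on the fibers. If these
have dimension less than $a$, then $H'$ is Cartier on a general one.
Kawamata--Viehweg vanishing gives $\chi(-iH')=0$ there for $0<i\le a$, so the
dimension is at least $\lfloor a\rfloor$.
\end{proof}

The next statement is the bound predicted by Debarre and de Jong, on which see
\cite{BR} and the recent \cite{Yu}. We use it only as a tool, and include a
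proof for completeness.

\begin{lem}\label{l:lines}
The variety of lines on $X$ has dimension at most $\max\{N-3,\,2N-d-3\}$. In
particular, it has dimension at most $2N-d-2$.
\end{lem}

\begin{proof}
Suppose that a larger irreducible family of lines $\ell$ sweeps out a subvariety
of codimension $s$ in $X$, with resolution $V$. The family has dimension at most
$-K_V\cdot\ell+n-s-3$, so we can choose $a$ with
$\max\{s+1,s+r\}<a<-K_V\cdot\ell$. Apply Lemma~\ref{l:mmp} with $\Delta=0$. A
general complete intersection $T$ of dimension $s+1$ in a general fiber avoids
the base locus of $H'$. Replace $V$ by a resolution dominating $V'$, and $T$ by
its proper transform. The projection formula gives
$(K_V+aH)\cdot H^s\cdot T<0$.

On the other hand, the top exterior power of the differential of $V\to X$ is a
section of $\Omega_X^s(K_V+rH)$ which is nonzero on $T$. So
$(K_V+(r-s)H)\cdot H^s\cdot T\ge0$ by Lemma~\ref{l:polar}. Hence $a<r-s$, a
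contradiction.
\end{proof}

\begin{defi}
A subvariety of $\P^N$ of codimension $s$ is \emph{of low type} if it is a
component of a limit, in the Chow variety, of smooth complete intersections of
$s$ hypersurfaces of degree $\mu$.
\end{defi}

The components of a specialization of a variety of low type are again of low
type. So are the components of its intersection with a hypersurface of degree at
most $\mu$. Indeed, this is clear for a generic hypersurface of degree $\mu$,
and the other cases follow by specialization. In particular, every component of
a set defined by equations of degree at most $\mu$ is of low type.

\begin{prop}\label{p:low}
No variety of low type and of codimension at most $3\mu$ in $\P^N$ is contained
in $X$.
\end{prop}

\begin{proof}
Suppose that $Z\subset X$ is such a variety, of codimension $s$ in $\P^N$. Let
$C_Z\subset\P^N\times(\P^N)^\vee$ be its conormal variety, and let $\check H$ be
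the hyperplane class of the second factor. Put $i=\lceil N/2\rceil$ and
\[
p(Z)=H^{N-s-i}\cdot\check H^{s-1+i}\cdot C_Z .
\]
The conormal variety of a component of a limit is a component of the limit of
the conormal varieties \cite{Kl}. Therefore $p(Z)$ is at most its value on a
smooth complete intersection:
\[
p(Z)\le\binom{s-1+i}{i}(\mu-1)^i\mu^s\le 2^Ne^{3N}\mu^i .
\]

Now let $\Lambda$ be general of dimension $s-1$, and impose on $(x,\xi)\in C_Z$
the $2(s-1)$ conditions $df_x|_\Lambda=0$ and $\xi|_\Lambda=0$. At a general
point of any component of $Z_\Lambda$, the space $\Lambda$ and the affine
tangent space of $Z$ span $\ker df_x$, so the only solution is $\xi=[df_x]$.
Thus the graph of $df$ over $Z_\Lambda$ is a union of proper components of this
intersection. Since $H$ and $\check H$ are globally generated, the rest of the
intersection contributes nonnegatively \cite[Section~12.2]{Fu}. On the graph we
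have $\check H=(d-1)H$. Intersecting with $\check H^iH^{N-2s+1-i}$ gives
\[
(d-1)^{s-1}p(Z)\ge(d-1)^{s-1+i}.
\]
Hence $(L/3)^{N/2}\le 2^Ne^{3N}$, which is false for large $N$.
\end{proof}

\section{Varieties with many lines}

Fix an integer $q$ with $2\le q\le N/10$.

\begin{defi}
Let $V$ be a normal projective variety with a finite morphism
$\nu\colon V\to\P^N$. Let $\M$ be a normal projective variety that is
generically finite over a subvariety of codimension at most $q$ of the
Grassmannian of lines, and let $\U\to\M$ be the universal line. We say that $V$
is \emph{$q$-ruled} by $\M$ if $\U\to\P^N$ factors through a surjection
$\U\to V$. A point of a general line of $\M$ is \emph{ordinary} if it is a
simple zero of $f$ on the line, and the differential of $\U\to\P^N$ has rank
$\dim V$ there.
\end{defi}

\begin{prop}\label{p:ruled}
Suppose that $V$ is $q$-ruled by $\M$.
\begin{enumerate}
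\item[(i)] A general line of $\M$ is not contained in $X$, and has at least
$d-4q$ ordinary points.
\item[(ii)] At an ordinary point the map $\U\to V$ is smooth, and its image is a
general point of a component of $\nu^*X$.
\item[(iii)] The divisor $\nu^*X$ is irreducible and reduced.
\end{enumerate}
\end{prop}

\begin{proof}
(i) A general line $\ell$ is not in $X$ by Lemma~\ref{l:lines}. Suppose that
$f|_\ell$ has $k$ distinct roots. The pairs of vectors spanning lines of $\M$
are dense in a cone of dimension at least $2N+2-q$. Restriction of $f$ maps this
cone to a cone of binary forms of dimension $k+1$. The fiber over zero is
nonempty, and has dimension at most $2N-d+2$ by Lemma~\ref{l:lines}. Hence
$k\ge d-q-1$, and at least $d-2q-2$ roots are simple.

The tangent space of $\M$ generates a subsheaf $\mathcal E$ of the normal bundle
$\O_\ell(1)^{N-1}$, of some rank $\rho$, and
$\deg\mathcal E+\rho=h^0(\mathcal E)\ge2N-2-q$. Its saturation has degree at
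most $\rho\le N-1$. So the rank of the differential drops at no more than $q$
points of $\ell$, and (i) follows.

(ii) Compose $\nu$ with a general linear projection to $\P^{\dim V}$. The
resulting map from $\U$ is smooth at the ordinary point. So the finite map
$V\to\P^{\dim V}$ has a formal section through the image of that point, and is
\'etale there because $V$ is normal. Thus $\U\to V$ is smooth at the point. The
second assertion follows, and we also see that the component in question has
multiplicity one.

(iii) Suppose that the support of $\nu^*X$ is the union of two divisors
$Z_1,Z_2$ with no common component. We can assume that $b\ge d/2$ of the roots
on a general line, counted with multiplicity, map to $Z_2$. After modifying $\M$
birationally, these roots define a divisor in $\U$ that is finite and flat over
$\M$ and maps to $Z_2$. We get a factorization $f=f'f''$ on $\U$, where $f''$
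defines this divisor and $f'$ has degree $d-b$ on the lines.

Take $y\in Z_1\smallsetminus Z_2$. The fiber of $\U\to V$ over $y$ is projective,
and its image in the space $\P^{N-1}$ of lines through $\nu(y)$ has dimension at
least $\dim\M+1-\dim V$. (To see this, replace $\M$ by its Stein factorization
over the Grassmannian.) On this fiber $f''$ is nowhere zero, and we normalize it
by $f''(y)=1$. The coefficients of the expansion of $f'$ at $y$ are then
sections of the pullbacks of $\O_{\P^{N-1}}(j)$, for $1\le j\le d-b$. Where they
all vanish, the line lies in $X$. Letting $y$ vary, we find a family of lines on
$X$ of dimension at least
\[
\dim\M-d/2-1\ge 2N-3-q-d/2>2N-d-2 .
\]
This contradicts Lemma~\ref{l:lines}.
\end{proof}

The next lemma rests on a theorem of Landsberg on osculating lines \cite{La},
which we reprove in the form we need.

\begin{lem}\label{l:osc}
Let $V\subset\P^N$ be swept out by an irreducible family of lines of codimension
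at most $q$, where $q+2\le\mu$. Then every point of $V$ lies on a subvariety of
$V$ that is of low type and of codimension at most $q$ in $\P^N$.
\end{lem}

\begin{proof}
By specialization it suffices to treat a general point $x$. Work in an affine
chart, and let $u$ be a vector of local equations of $V$. Consider the pairs
$(x,w)$ with $x\in V$ and $u(x+\lambda w)=O(\lambda^{q+3})$. Let $\mathcal Y$ be
a component of this set containing the pairs given by our lines. The components
of its general fiber $\mathcal Y_x$ have dimension at least $N-q$, and are of
low type. It is enough to show that $x+\mathcal Y_x\subset V$.

If not, then $u(x+\lambda w)$ has finite order $l+1$, with $l\ge q+2$, at a
general point of $\mathcal Y$. Write
$du_{x+\lambda w}=\sum\Gamma_i\lambda^i$. Tangent vectors to $\mathcal Y$
satisfy
\[
\Gamma_i(\dot x)+\Gamma_{i-1}(\dot w)=0\qquad(1\le i\le l),
\]
and every $\dot x\in T_xV=\ker\Gamma_0$ occurs. Say that a vector has level $j$
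if it is killed by $\Gamma_0,\dots,\Gamma_{j-1}$ but not by $\Gamma_j$. Then $w$
has level $l$, and if $\dot x$ has level $j\ge1$, then $\dot w$ has level $j-1$.
So all levels up to $l$ occur, and $\bigcap_{i<l}\ker\Gamma_i$ has codimension
at least $l-1>q$ in $T_xV$. This is absurd, as it contains the tangent space of
$\mathcal Y_x$.
\end{proof}

\section{Arcs and discs}

From now on $X$ is as in Theorem~A. Let $R=\C[[\pi]]$, and let $\Omega$ be the
algebraic closure of $\C((\pi))$, with $|\pi|=e^{-1}$. We give $\Omega^N$ the
maximum norm. A variety over $\Omega$ is defined over a finite extension $R'$ of
$R$, and its \emph{reduction} is the special fiber of its closure over $R'$.

We will use the following \emph{maximum principle}. Let $Z\subset\A^N_\Omega$ be
a variety meeting the unit ball. Let $\psi$ be a function that is regular on a
dense open set of $Z$, and bounded on the part of this set in the unit ball. Let
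$\mathcal Z$ be a normal finite cover of the closure of $Z$ in $\A^N_{R'}$. Then
the supremum of $|\psi|$ on the unit ball is attained at all points reducing to
a general point of a suitable component of the special fiber of $\mathcal Z$.
Indeed, no horizontal pole of $\psi$ meets the special fiber. So a power of
$\psi$, divided by a constant, is regular along that fiber and nonzero on one of
its components.

\begin{defi}\label{d:arc}
Let $Y\to X$ be a birational morphism with $Y$ smooth, and let $E\subset Y$ be a
prime divisor with local equation $z_1$. Near the points of a dense open set
$E^\circ$ of the smooth locus of $E$, the cokernel of
$\Omega_X\to\Omega_Y(\log E)$ is $\bigoplus_{i=1}^n\O_Y/(z_1^{a_i})$, where
\[
a_1\ge\dots\ge a_n\ge0,\qquad \textstyle\sum a_i=A(E).
\]
An \emph{$E$-arc} is the image in $X(R)$ of an arc of $Y$ meeting $E$
transversally at a point of $E^\circ$.
\end{defi}

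Fix an $E$-arc $\gamma$, and affine coordinates such that $x_1,\dots,x_n$ are
local coordinates of $X$ at $\gamma(0)$.

\begin{lem}\label{l:tri}
There are linear forms $\xi_1,\dots,\xi_n$, obtained from $x_1,\dots,x_n$ by a
matrix in $\mathrm{GL}_n(R)$, and series
$\eta_i\in R[[y_{i+1},\dots,y_n]]$ without constant term, with the following
properties.
\begin{enumerate}
\item[(i)] Each $\partial\eta_i/\partial y_k$ is divisible by $\pi^{a_k}$.
\item[(ii)] Suppose that $\gamma+w\in X(\Omega)$, that $|w|<1$, and that
\begin{equation}\label{e:tri}
\xi_i(w)=\eta_i(y)+\pi^{a_i}y_i\qquad(1\le i\le n)
\end{equation}
for some $y$ with $|y|<1$. Then $|g(\gamma+w)|\le e^{-\ord_E(g)}$ for every
complex polynomial $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_1,\dots,z_n$ be local coordinates on $Y$, and let $z_i(\pi)$ be the
coordinates of the lift of $\gamma$. Substitute $z_1=z_1(\pi)(1+s_1)$ and
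$z_i=z_i(\pi)+s_i$ for $i>1$. This maps the polydisc $|s|<1$ to points of $X$
where the inequality in (ii) holds, and it pulls back a frame of
$\Omega_Y(\log E)$ to a frame. Thus the functions $x_i-x_i(\gamma)$ become
elements of $R[[s]]$, and the minors of size $n-k+1$ of their Jacobian matrix
generate the ideal $(\pi^{a_k+\dots+a_n})$. After linear changes in the $x_i$
and in the $s_i$, we get functions $\xi_i$ with linear parts $\pi^{a_i}s_i$.

We construct $y_i\in R[[s]]$, with linear part $s_i$, by descending induction.
Use $s_1,\dots,s_i,y_{i+1},\dots,y_n$ as coordinates. Let $k\ge i$, and let
$\zeta$ be one of the first $k$ of them. The Jacobian of
$(\xi_i,\xi_{k+1},\dots,\xi_n)$ with respect to $(\zeta,y_{k+1},\dots,y_n)$ is
$\pi^{a_{k+1}+\dots+a_n}\,\partial\xi_i/\partial\zeta$. So
$\partial\xi_i/\partial\zeta$ is divisible by $\pi^{a_k}$. We can therefore take
\[
\eta_i=\xi_i|_{s_1=\dots=s_i=0},\qquad y_i=\pi^{-a_i}(\xi_i-\eta_i).
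\]
The $y_i$ are coordinates on the polydisc. As a point of $X$ with the same
reduction as $\gamma$ is determined by the $\xi_i$, this proves (ii).
\end{proof}

Solving \eqref{e:tri} formally, we get $y_i=\sum_{j\ge1}y_{i,j}(w)$, where
$y_{i,j}$ is a form of degree $j$ with coefficients in $\C((\pi))$. We say that
$w$ is \emph{$\tau$-good} if $|w|\le1$ and $|y_{i,j}(w)|\le e^{j\tau}$ for all
$i,j$. In this case \eqref{e:tri} has a solution with $|y|<1$ at every point
$\lambda w$ with $|\lambda|<e^{-\tau}$. Only a few of these inequalities need to
be imposed. Given an integer $J\ge1$, put $a_{n+1}=\tau_{n+1}=0$ and
\[
\tau_i=\frac1J\sum_{k\ge i}k(a_k-a_{k+1}),\qquad\text{so that}\qquad
\tau_i\le\tau_1=A(E)/J .
\]

\begin{lem}\label{l:taylor}
Let $\|\cdot\|$ be an ultrametric algebra seminorm on $\C((\pi))[w]$ such that
the coordinates have seminorm at most one. Suppose that
$\|y_{k,j}\|\le e^{j\tau_k}$ for all $k>i$ and all $j$. Then
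$\|y_{i,j}\|\le e^{a_i+j\tau_i}$ for all $j$, and
$\|y_{i,j}\|\le e^{j\tau_i}$ whenever $ij\ge J$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:tri}(i), $y_{i,j}$ is a sum of terms of seminorm at most
$e^{a_i-a_k+j\tau_k}$, with $i<k\le n+1$. It remains to note that
$\tau_i-\tau_k\ge(i/J)(a_i-a_k)$.
\end{proof}

\section{Proof of Theorem B}

Write $K=\C(t)$. The \emph{height} of a projective point $x$ over $\ov K$ is
$\hgt(x)=\sum_v\log|x|_v$. Here $v$ runs over $\P^1$, and each term is averaged
over the embeddings in $\Omega$, above $v$, of a field of definition. We need
the following form of Zhang's inequality on successive minima \cite{Zha}.

\begin{lem}\label{l:small}
Consider $k$ forms on $\P^M_K$, of degrees $j_i$, whose coefficients are
polynomials in $t$ of degree at most $e_i$. Let $\epsilon>0$, and assume that
$k':=k+\epsilon^{-1}\sum e_i/j_i\le M-2$. Then their zero locus contains a
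variety over $\ov K$, of codimension at most $k'$, in which the points of height
less than $2\epsilon$ are dense.
\end{lem}

\begin{proof}
Let $P$ be the class of a fiber of $\P^M\times\P^1\to\P^1$. For a horizontal
subvariety $B$ of dimension $b$, put
$\eta(B)=(H^b\cdot B)/(H^{b-1}\cdot P\cdot B)\ge0$. Imposing the equations one
at a time, and choosing each time a horizontal component with the least $\eta$,
we reach a variety $B$ with $\eta(B)\le\sum e_i/j_i$. If $H-\epsilon P$ is big
on $B$, then some divisor in $B$ has $\eta\le\eta(B)-\epsilon$, and we replace
$B$ with it. The process stops in codimension at most $k'$. Then $H-2\epsilon P$
is not pseudo-effective on $B$, so it is negative on a covering family of curves
\cite{BDPP}. These curves are the required points.
\end{proof}

We call the given points $v$ \emph{marked}, and write $A_v=A(E_v)$. Choose $t$
so that $\infty$ is not marked, and write $Q=(Q_0,\dots,Q_N)$ with coprime
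polynomials. Choose $x_0$ so that $X\cap\{x_0=0\}$ is smooth and $Q_0$ does not
vanish at the marked points. We write the points of the chart $x_0\ne0$ as
$Q+w$, where $w=(0,w_1,\dots,w_N)$, and we expand
\[
f(Q+w)=f_0+f_1(w)+\dots+f_d(w).
\]

At a marked point, the arc of $X$ that has the same local coordinates
$x_1,\dots,x_n$ as $Q$ is congruent to an $E_v$-arc modulo $\pi^{\beta A_v}$. It
is therefore an $E_v$-arc itself \cite[Lemma~3.4]{DL}, and we apply Section~4 to
it. Thus
\begin{equation}\label{e:good}
|g(Q+\lambda w)|_v\le e^{-\ord_{E_v}(g)}
\quad\text{if $w$ is $\tau$-good, $|\lambda|<e^{-\tau}$, and $Q+\lambda w\in X$.}
\end{equation}
Set $J=\lceil12rL\rceil$ and $\tau_v=A_v/J$.

\subsection*{Step 1}
We construct a cone in $\A^N_K$ such that, at every marked $v$, each vector $w$
of the cone with $|w|\le1$ is $\tau_v$-good and satisfies
\begin{equation}\label{e:f}
|f_j(w)|\le e^{j\tau_v-\beta A_v}\qquad\text{for all }j\ge0 .
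\end{equation}

We choose a form $u_{i,j}\in\C[t][w]$ of degree $j$ for each pair with $ij<J$,
by descending induction on $i$. At a marked point, consider the quotient of the
Gauss norm modulo the forms already chosen, and put
$k=\lfloor j\tau_i\rfloor$. By Lemma~\ref{l:taylor}, $y_{i,j}$ is congruent to a
form $y'$ such that $\pi^{a_i+k}y'$ has coefficients in $R$. We require that
\[
u_{i,j}\equiv\pi^{a_i+k}y'\pmod{\pi^{a_i}}
\]
at every marked point. Modulo $u_{i,j}$, the seminorm of $y_{i,j}$ is then at
most $e^{j\tau_i}$, and the induction continues. Since $a_i\le A_v/i$, we can
take $u_{i,j}$ of degree at most $2rh/i$ in $t$.

For $1\le j<\beta J$ we add a form $u_j$, of degree at most $2\beta rh$ in $t$,
that is congruent to $f_j$ modulo $\pi^{\beta A_v}$ at every marked $v$. This
gives \eqref{e:f}, which is automatic for $j=0$ and for $j\ge\beta J$.

\subsection*{Step 2}
We look for pairs $(w,w')\in\P^{2N-1}$ whose span lies in this cone. A form of
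degree $j$ gives $j+1$ equations of degree $j$. So there are
$O(\beta^2J^2)=O(N/L^2)$ equations, and the sum $\sum e_i/j_i$ of
Lemma~\ref{l:small} is $O(\beta^2Jrh)=O(hN/L^3)$. Taking $\epsilon=h/20$, we get
a variety of pairs, of codimension at most $c$, in which the points of height
less than $h/10$ are dense.

These pairs span a family $\mathcal L$ of lines in the hyperplane at infinity,
of codimension at most $c$. Our planes are the joins of these lines with $Q$.
Let $V$ be their union, and write its affine part as $Q+W$, where $W$ is a cone.
The normalization of $V$ is $c$-ruled by the lines in the planes, and that of
$\P(W)$ is $c$-ruled by $\mathcal L$ in $\P^{N-1}$. By
Proposition~\ref{p:ruled}, both
\[
Z=V\cap X\qquad\text{and}\qquad Z_\infty=\P(W)\cap X
\]
are irreducible.

For a pair of height less than $h/10$, the heights of the $d$ roots of the
binary form $f_d(aw+bw')$ add up to less than $dh/10$. At least half of the
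roots are ordinary, so some ordinary root has height less than $h/5$. Hence
\emph{the points of height less than $3h/10$ are dense in $Z_\infty$.}

\subsection*{Step 3}
Fix a form $g$ as in the theorem that does not vanish on $Z$, and view it as the
function $g(Q+w)$ on the affine part of $Z$. At a place $v$ of $K$ we rescale
$Q$ and $w$ so that $|Q|_v=1$; this matters only at $\infty$. We set
$g_v=\pi^{-m_v}g$, with $m_v=0$ if $v$ is not marked.

\begin{lem}\label{l:aux}
Let $v$ be marked. Every $w_0\in W(\Omega)$ with $|w_0|\le e^{-\tau_v}$ lies on
a subvariety $\Theta\subset W_\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] No component of the reduction of $Q+\Theta$ is contained in $X$.
\item[(ii)] If $w\in\Theta$, $|w|\le1$ and $|f(Q+w)|=1$, then at least $\mu$
roots $\lambda$ of $f(Q+\lambda w)$, counted with multiplicity, satisfy
$|\lambda|<1$ and $|g_v(Q+\lambda w)|\le1$.
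\end{enumerate}
\end{lem}

\begin{proof}
By Step~1 we have $|y_{i,j}(w_0)|\le1$ and $|f_j(w_0)|\le e^{-\beta A_v}$ for
all $i,j$. Put $J'=\lfloor N/L^2\rfloor$. Start from the subvariety of $V$
through $Q+w_0$ given by Lemma~\ref{l:osc}, and impose the equations
\[
y_{i,j}(w)=y_{i,j}(w_0)\quad(ij<J'),\qquad f_j(w)=f_j(w_0)\quad(1\le j<\mu)
\]
one at a time, always keeping a component through $w_0$. There are at most
$J'(1+\log J')+\mu\le2\mu$ equations, each of degree at most $\mu$. So the
closure of the resulting variety $Q+\Theta$ is of low type and of codimension at
most $3\mu$, and (i) follows from Proposition~\ref{p:low}.

Let $w$ be as in (ii), and put $\rho=A_v/J'$. By Lemma~\ref{l:taylor}, applied
with $J'$ to evaluation at $w$, the vector $w$ is $\rho$-good. Some coefficient
$f_j(w)$ has absolute value one, while those with $j<\mu$ have absolute value at
most $e^{-\beta A_v}<e^{-d\rho}$. The Newton polygon shows that at least $\mu$
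roots satisfy $|\lambda|<e^{-\rho}$, and we conclude by \eqref{e:good}.
\end{proof}

\subsection*{Step 4}
Let $\delta$ be the \emph{order of growth} of $g$ on $Z$. This is the least
$\delta\ge0$ such that $\ord_D(g)\ge\delta\min_i\ord_D(w_i)$ for every prime
divisor $D$ at infinity on the normalization of $Z$.

Suppose that $\delta=0$. Then $g(Q+w)$ is a constant in $\ov K$. It satisfies
$|g_v|\le1$ at every place. At a marked place this follows from
Lemma~\ref{l:aux}. At the others it follows because $Z$ meets the unit ball, as
$f_d$ does not vanish on the reduction of $W$ (Proposition~\ref{p:ruled}(i)).
Since $\sum m_v=mh$, the constant is a complex multiple of $\prod(t-v)^{m_v}$.
This is the assertion of the theorem.

We assume from now on that $\delta>0$, and look for a contradiction. Replacing
$g$ by a power, we can take $\delta$ to be an integer. At each place, define
$M_v$ by
\[
\sup\{|g_v(Q+w)| : Q+w\in Z(\Omega),\ |w|\le1\}=e^{\delta M_v}.
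\]
Clearly $M_v\le0$ if $v$ is not marked. We claim that
\begin{equation}\label{e:growth}
|g_v(Q+w)|\le e^{\delta M_v}\max\{1,|w|\}^\delta\qquad\text{on }Z(\Omega).
\end{equation}
By Proposition~\ref{p:ruled}(i), $f_d$ vanishes on no component of the reduction
of $W$. So a general complex linear projection $\A^N\to\A^{\dim Z}$ is finite on
$Z$, and preserves $|w|$ at the points of $Z$ where $|w|>1$. The $i$-th
coefficient of the characteristic polynomial of $g_v$ under this projection is a
polynomial of degree at most $i\delta$. It is bounded by $e^{i\delta M_v}$ on
the unit ball, and \eqref{e:growth} follows.

Consider the closure of $\{(1:w:z)\mid Q+w\in Z,\ z^\delta=g(Q+w)\}$ in
$\P^{N+1}$. By the choice of $\delta$, over a general $y\in Z_\infty$ it has a
point $(0:y:z)$ with $z\ne0$. By Step~2 we can assume that $\hgt(y)<3h/10$.
Passing to the limit in \eqref{e:growth}, and undoing the rescaling, we get
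\[
|z|_v\le\big(|Q|_v^me^{-m_v}\big)^{1/\delta}\,e^{M_v}\,|y|_v/|Q|_v .
\]
The product formula gives $0\le\sum M_v+\hgt(y)-h$, and so $\sum M_v>7h/10$. In
the remaining steps we prove that
\begin{equation}\label{e:main}
M_v\le3L\tau_v\qquad\text{at every marked place.}
\end{equation}
This gives $\sum M_v\le6Lrh/J\le h/2$, which is the desired contradiction.

\subsection*{Step 5}
Fix a marked place, write $M=M_v$ and $\tau=\tau_v$, and assume that $M>0$.

\begin{lem}\label{l:line}
There are a plane $\Pi$ of our family and a line $\ell\subset\Pi$, defined over
$\Omega$, such that the reduction of $\ell$ meets $X$ only at affine points, and
$|g_v|=e^{\delta M}$ at no fewer than $d-4c$ points of $\ell\cap X$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the normalization of the closure of $V$ over $R'$. Let $\M$
be the $\P^2$-bundle of lines in our planes, over the normalization of the
closure of $\mathcal L$, and let $\U$ be its universal line. After enlarging
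$R'$, we can assume that the special fibers are reduced. The map
$\U\to\mathcal V$ is onto. So the normalization of each component $V_a$ of the
special fiber of $\mathcal V$ is $c$-ruled by a component $\M_a$ of the special
fiber of $\M$. By Proposition~\ref{p:ruled}, the zero locus $Z_a$ of $f$ on
$V_a$ is irreducible, and a general line of $\M_a$ has $d-4c$ ordinary points,
which map to general points of $Z_a$.

The proof of Proposition~\ref{p:ruled}(ii), carried out over $R'$, shows that
$\U\to\mathcal V$ is smooth at these points. So $\{f=0\}\subset\mathcal V$ is
smooth over $R'$ at the generic point of each $Z_a$. By the maximum principle,
there is an index $a$ such that $|g_v|=e^{\delta M}$ at all points reducing to a
general point of $Z_a$. Any lift of a general point of $\M_a$ has the required
properties. Note here that the line at infinity of the reduced plane is not in
$X$, by Lemma~\ref{l:lines}.
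\end{proof}

Choose $\alpha\in\Omega$ with $1<|\alpha|<e^{\delta M}$, and with $|\alpha|$
different from the values of $|g_v|$ on $\ell\cap X$. Put $g'=g_v-\alpha$. Then
$g'$ satisfies \eqref{e:growth}, and $|g'|\ge1$ on $\ell\cap X$. By Step~1 and
\eqref{e:good}, it has no zero on $Z$ with $|w|<e^{-\tau}$. For $w\in W$ with
$f_d(w)\ne0$, set
\[
\Psi(w)=f_d(w)^\delta\prod_{i=1}^dg'(Q+\lambda_iw),
\]
where the $\lambda_i$ are the roots of $f(Q+\lambda w)$. This is a rational
function on $W$, homogeneous of degree $\delta d$.

We bound $\Psi$ from below on $\Pi$. Choose linear coordinates $(w_1,w_2)$ on
$\Pi$, centered at $Q$ and preserving the norm. For a line
$b_0+b_1w_1+b_2w_2=0$, let $\Psi_\Pi(b)$ be $f_d(b_2,-b_1)^\delta$ times the
product of the values of $g'$ at its $d$ intersections with $X$. By
\eqref{e:growth} this function is locally bounded where $(b_1,b_2)\ne0$, so it
is a form of degree $\delta d$. It can vanish only on lines through one of the
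finitely many zeros of $g'$, or points at infinity, of $X\cap\Pi$. Hence it is a
constant times a product of $\delta d$ linear forms of norm one, each given by
evaluation at such a point.

None of these points has $|w|<e^{-\tau}$. So each linear factor has absolute
value at least $e^{-\tau}$ at a unit vector $(0,b_1,b_2)$ with general
reduction, whereas it has absolute value at most one at $\ell$. This gives a
unit vector $\hat w\in W$ with $f_d(\hat w)\ne0$ and
$|\Psi(\hat w)|\ge e^{\delta M(d-4c)-\delta d\tau}$. For
$w_0=\pi^\tau\hat w$ we obtain
\begin{equation}\label{e:lower}
|\Psi(w_0)|\ge e^{\delta M(d-4c)-2\delta d\tau}.
\end{equation}

\subsection*{Step 6}
For $|w|\le1$ we have
$|f_d(w)|\prod\max\{1,|\lambda_i|\}=\max_j|f_j(w)|\le1$. Thus $\Psi$ is bounded
on the unit ball, by \eqref{e:growth}. Let $\Theta\ni w_0$ be as in
Lemma~\ref{l:aux}. By the maximum principle and part (i) of that lemma, there is
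a point $w\in\Theta$ with
\[
|w|\le1,\qquad |f(Q+w)|=1,\qquad f_d(w)\ne0,\qquad |\Psi(w)|\ge|\Psi(w_0)| .
\]
By part (ii), we have $|g'|=|\alpha|$ at $\mu$ of the roots. Using
\eqref{e:growth} at the others, we get
$|\Psi(w)|\le e^{\delta M(d-\mu)}|\alpha|^\mu$. Comparing with \eqref{e:lower},
and letting $|\alpha|$ tend to one, we find
\[
M\le\frac{2d\tau}{\mu-4c}\le3L\tau .
\]
This is \eqref{e:main}, and the proof of Theorem~B is complete. \qed

\section{Extension of fibrations}

We now prove Theorem~A(i). Put $s=\dim S$, and write $\phi=(g_0:\dots:g_l)$ with
forms of degree $m$ having no common divisor on $X$. Resolve $\phi$ by a smooth
model $Y\to X$, and let $C$ be a general member of a family of free rational
curves on $Y$ that are contracted in $S$. It meets the exceptional locus
transversally, at points $v$ of the open sets $E_v^\circ$ of some prime divisors
$E_v$ \cite[II.3]{Ko2}. Put
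\[
h=H\cdot C,\qquad k_v=A(E_v)-1\ge1,\qquad m_v=\min_i\ord_{E_v}(g_i),\qquad
b_v=\beta A(E_v).
\]
Since $K_Y\cdot C<0$ and $C$ is contracted, we have
\begin{equation}\label{e:NF}
\sum k_v<rh\qquad\text{and}\qquad\sum m_v=mh .
\end{equation}
In particular $\sum A(E_v)\le2rh$, and $\sum b_v\le\theta h$ where
$\theta:=2\beta r\le5rL^2$.

We deform $C$ out of $X$. Consider the data consisting of a morphism
$Q\colon\P^1\to\P^N$ of degree $h$, distinct points $v\in\P^1$, and, for each
$v$, a jet of $Y$ modulo $\pi^{b_v}$ that is transversal to $E_v^\circ$ and maps
to the jet of $Q$ at $v$. Each $v$ contributes $1+(nb_v-1)$ parameters and
$Nb_v$ equations. Forgetting the jet on $Y$ has fibers of dimension $k_v$
\cite[Lemma~3.4]{DL}, and $Q$ determines the points $v$ up to finite ambiguity.
So there is an irreducible family $\mathcal P$ of such maps $Q$, containing the
general deformations of $C$ in $Y$, with
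\begin{equation}\label{e:dim}
\dim\mathcal P\ge(N+1)h+N-\sum(b_v+k_v).
\end{equation}
This exceeds the dimension $rh+n$ of the space of free maps of degree $h$ to
$X$. As the curves of $\mathcal P$ cover $X$, it follows that they cover $\P^N$.

Apply Theorem~B to the geometric generic point of $\mathcal P$, and spread out.
Through a general point $z$ of a general $Q$ we obtain a family of lines $\ell$,
of dimension at least $N-1-c$, such that $\phi$ is constant on the non-base
points of $\ell\cap X$. The constant does not depend on $\ell$, nor on the point
$z$ of $Q$. All these lines form an irreducible family $\M$, by which $\P^N$ is
$c$-ruled. Ordinary points are general in $X$, so they are not base points. Thus
$\phi$ induces a dominant map $\M\rat S$. Looking at the lines through $z$, we
also see that $s\le c$.

A component of the fiber of $\M\rat S$ over a general $\sigma\in S$ has
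codimension at most $2c$ in the Grassmannian. Let $G$ be the variety it sweeps
out. By Proposition~\ref{p:ruled}, $G\cap X$ is irreducible. A point that is
ordinary both for $\M$ and for this component is general in $G\cap X$, and lies
in the fiber $F_\sigma$ of $\phi$. Hence
\begin{equation}\label{e:cut}
G\cap X\subset F_\sigma,\qquad\text{and so}\qquad\dim G\le N-s .
\end{equation}
Therefore the image of the universal line in $\P^N\times S$ has dimension $N$.
Let $\nu\colon V\to\P^N$ be the normalization of $\P^N$ in the function field of
this image, and let $\Phi\colon V\rat S$ be the induced map. Then $V$ is
$c$-ruled by $\M$, and $\Phi$ is constant on the lines. By
Proposition~\ref{p:ruled} again, $\nu^*X$ is irreducible and reduced, and
$\Phi=\phi\circ\nu$ on it. In particular, $\nu$ is \'etale over a general point
$x\in X$.

We claim that $\nu$ is an isomorphism. Otherwise, two preimages of $x$ give
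distinct local branches $\Phi_1,\Phi_2$ of $\Phi$ near $x$, both extending
$\phi$. Their fibers through $x$ are smooth germs of dimension $N-s$ containing
the fiber of $\phi$. As $x$ is general, these germs are distinct and meet only
along that fiber. Each of them contains the germs of a closed family of lines
through $x$ of codimension at most $c$ in $\P^{N-1}$. The two families intersect
in dimension at least $N-1-2c$, while the lines on $X$ through $x$ form a family
of dimension at most $r-2$. So the two germs share a line that is not in $X$.
This contradiction proves the claim.

Thus $\Phi\colon\P^N\rat S$ extends $\phi$. Each component of its general fiber
is one of the varieties $G$, and meets $X$ exactly in $F_\sigma$ by
\eqref{e:cut}. At a general point of $F_\sigma$ the fiber of $\Phi$ is smooth
and transversal to $X$. Hence it is irreducible, and $G\cdot X=F_\sigma$.

Finally, $\Phi$ is constant on a general $Q\in\mathcal P$. So $G$ is covered by
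a family of such curves of dimension $\dim\mathcal P-s$. A general one lifts to
a free curve on any resolution $\widetilde G$ of $G$, and \eqref{e:dim} gives
\begin{equation}\label{e:KG}
-K_{\widetilde G}\cdot Q\ge(N+1)h-\sum(b_v+k_v)>(d-\theta)h .
\end{equation}
This completes the proof of Theorem~A(i). \qed

\section{The dimension of the base}

Suppose that $\dim S\ge r$. Composing with a general projection to $\P^r$ and
taking the Stein factorization, we can assume that $\dim S=r$. We keep the
notation of Section~6. The general fibers $F$ and $G$ have dimensions $d-2$ and
$d-1$. We first show that $F$ is a linear section of $X$, and then that it
cannot be uniruled.

\subsection*{Step 1}
Choose $\widetilde G$ so that the proper transform of $F$, still denoted by $F$,
is smooth. The marked points of the curves $Q$ map to the centers of the $E_v$,
which do not contain $F$. After blowing up repeatedly the loci swept out by
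these points, we can assume that a general $Q$ does not meet $F$ at its marked
points. Then $F\cdot Q\le dh-\sum b_v$. Put $a=r+5$ and $x=1-a/(d-\theta)$. By
\eqref{e:NF} and \eqref{e:KG},
\[
(K_{\widetilde G}+xF+aH)\cdot Q
\le-rh+\sum k_v+(1-x)\Big(\sum b_v-\theta h\Big)<0 .
\]
Let $\widetilde G\rat G'$ be given by Lemma~\ref{l:mmp}.

The divisor $F$ is not contracted, and its transform $F'$ is ample on the fibers
of $G'$. Indeed, otherwise some transform of $F$ is covered by curves of an
extremal ray on which it is nonpositive, so that $K+F+aH$ is negative on the
ray. By adjunction, $K_F+aH$ is then not pseudo-effective. But $K_F+rH$ is
effective, because $K_Y+rH$ is.

On a general fiber of $G'$, write $F'\equiv(d-b)H'$ and
$K_{G'}+F'\equiv\kappa H'$. Here $b\ge0$, since $F$ is a component of the
pullback of $X$. Moreover,
\begin{equation}\label{e:kappa}
\kappa<(1-x)(d-b)-a=(1-x)(\theta-b)\le(1-x)\theta=o(1),
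\end{equation}
where $o(1)$ refers to $N\to\infty$ and is uniform in all other data.

Let $T$ be a general complete intersection of dimension $r+2$ in a component of
a general fiber of the normalization of $F'$. It avoids the base locus of $H'$.
Replace $F$ by a smooth model that dominates $F'$ and on which the Gauss maps of
$F$ and of $G$ are morphisms, and replace $T$ by its proper transform. For
divisors $D,D'$ on $F$, write
\[
\langle D,D'\rangle=\frac{D\cdot D'\cdot H^r\cdot T}{H^{r+2}\cdot T},
\qquad\langle D\rangle=\langle D,H\rangle .
\]
Adjunction gives $\langle K_F\rangle\le\kappa$.

\subsection*{Step 2}
Let $\T_F\subset\T_G\subset\O_F^{N+1}$ be the bundles of affine tangent spaces
given by the two Gauss maps, and let $P$ be the nef class $-c_1(\T_G)$. Away
from the base locus of $H'$, the Pl\"ucker coordinates of the tangent spaces of
$G$ are sections of $K_{G'}+dH'$, and they do not all vanish on $F'$. Hence
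$\langle P\rangle\le\kappa+b$.

Let $B$ be the zero divisor of the nonzero map
$df\colon\T_G/\T_F\to\O_F((d-1)H)$. The bundle $\T_F$ defines a subbundle of
$T_X$ of corank $r$ and determinant $B-P$, to which the tangent bundle of $F$
maps generically isomorphically. So $K_F-(P-B)$ is effective, and
$\Omega_X^r(P-B+rH)$ has a nowhere vanishing section. By Lemma~\ref{l:polar},
\[
0\le\langle P-B\rangle\le\kappa\qquad\text{and}\qquad
\langle P,B\rangle\le\langle P,P\rangle\le\langle P\rangle^2,
\]
the last inequality being the Hodge index theorem. As $\kappa\ge0$, it follows
from \eqref{e:kappa} that $b<\theta$, and so $\langle P\rangle\le\theta+1$.

Along $B$ the bundle $\T_G$ is tangent to $X$. It gives a nowhere vanishing
section of $\Omega_X^{r-1}(P+(r-d)H)$ on each component of $B\cap T$. Thus
Lemma~\ref{l:polar} yields $\langle P,B\rangle\ge(d-1)\langle B\rangle$.
Altogether,
\[
\langle P\rangle\le\kappa+\langle B\rangle
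\le\kappa+\frac{(\theta+1)^2}{d-1}=o(1).
\]

If the Gauss map of $G$ is not constant on $F$, then a pencil in $|P|$ gives a
nonzero section of $\Omega_F(2P)$. This in turn gives a section of
$\Omega_X^{r+1}(K_F+rH+2P)$ which is nonzero on $T$. By Lemma~\ref{l:polar} we
get $\langle K_F\rangle+2\langle P\rangle\ge1$, which is impossible. Therefore
$F$ maps into a linear space $\Pi\cong\P^{d-1}$.

\subsection*{Step 3}
Let $F$ denote again the fiber in $X$. Since the Gauss map of $X$ is finite, the
singular locus of $X\cap\Pi$ has dimension at most $r-1$. So $F=X\cap\Pi$ is a
normal hypersurface with trivial canonical class. Being uniruled, it does not
have canonical singularities, or equivalently rational singularities. Let
$\mathfrak j$ be its Jacobian ideal in $\Pi$. By \cite[Theorem~1.1]{CKM}, the
ideal $(f)+\mathfrak j^2$ has log canonical threshold at most one. So there is a
divisor $E$ over $\Pi$ with
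\[
\ord_E(f)\ge A(E)\qquad\text{and}\qquad\ord_E(\mathfrak j)\ge A(E)/2 .
\]

The spaces $\Pi=\Pi_\sigma$ form an $r$-dimensional family covering $\P^N$.
Write them as graphs $x''=\Lambda_\sigma x'$, and put
$f_\sigma(x')=f(x',\Lambda_\sigma x')$. Then
\[
\frac{\partial f_\sigma}{\partial\sigma_k}
=\sum_{i=1}^r\ell_{ik}(x')\,\frac{\partial f}{\partial x_i''},
\]
where the $\ell_{ik}$ are linear forms. Their determinant is nonzero, and
defines a divisor $\Gamma\subset\Pi$ of degree $r$.

For general $\sigma$ the left hand side is integral over
$(f_\sigma)+\mathfrak j$. This is Teissier's form of Bertini's theorem: on a log
resolution of the family one lifts $\partial/\partial\sigma_k$ locally to a
logarithmic vector field, which sends $f_\sigma$ to a multiple of itself. At a
singular point of $F$, one of the $\partial f/\partial x_i''$ is a unit. So
Cramer's rule gives $\ord_E(\Gamma)\ge A(E)/2$. It follows that
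\[
\Delta=(1-\epsilon)F+2\epsilon\Gamma,\qquad\epsilon=\frac1{4r},
\]
is not klt on $\Pi$. Let $\Sigma\ne\emptyset$ be the scheme defined by its
multiplier ideal.

Since $2\epsilon\Gamma$ has degree $1/2$, the scheme $\Sigma$ is supported in
$F$. By a lemma of Pukhlikov \cite{Pu1}, a divisor cut on a smooth hypersurface
by a form of degree $r$ has multiplicity at most $r$ along every curve. We apply
this to a general linear section of $F$ of codimension $r$. It shows that
$2\epsilon\Gamma|_F$ has multiplicity at most $1/2$ outside a set of dimension
at most $r$. Inversion of adjunction on the smooth locus of $F$ now gives
$\dim\Sigma\le r$.

On the other hand, $-(K_\Pi+\Delta)$ has degree $\epsilon d-1/2$. Nadel's
vanishing theorem \cite[Theorem~9.4.8]{Laz} gives $\chi(\O_\Sigma(-j))=0$ for
$0<j<\epsilon d-1/2$. As $d/(4r)>r+2$, the Hilbert polynomial of $\Sigma$ has
more zeros than its degree. This contradiction completes the proof of Theorem~A.
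\qed

\begin{thebibliography}{BCHM}

\bibitem[BR]{BR} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of
hypersurfaces}, Duke Math. J. 170 (2021).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type}, J. Amer.
Math. Soc. 23 (2010).

\bibitem[BBPZ]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and
Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces},
arXiv:2611.15702.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CKM]{CKM} R.~Cluckers, J.~Koll\'ar and M.~Musta\c t\u a, \emph{The log
canonical threshold and rational singularities}, arXiv:2202.08425.

\bibitem[dF1]{dF1} T.~de Fernex, \emph{Birationally rigid hypersurfaces},
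Invent. Math. 192 (2013); erratum, ibid. 203 (2016).

\bibitem[dF2]{dF2} T.~de Fernex, \emph{Fano hypersurfaces and their birational
geometry}, arXiv:1307.7482.

\bibitem[DL]{DL} J.~Denef and F.~Loeser, \emph{Germs of arcs on singular
algebraic varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem[ELM]{ELM} L.~Ein, R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Contact
loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem[Fi]{Fi} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled},
arXiv:2611.22972.

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection Theory}, Springer, 1998.

\bibitem[Ho]{Ho} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces
of degree at least five}, arXiv:2610.10509.

\bibitem[IM]{IM} V.~A.~Iskovskikh and Yu.~I.~Manin, \emph{Three-dimensional
quartics and counterexamples to the L\"uroth problem}, Mat. Sb. 86 (1971).

\bibitem[Kl]{Kl} S.~Kleiman, \emph{About the conormal scheme}, in Complete
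Intersections, Lecture Notes in Math. 1092, Springer, 1984.

\bibitem[Ko1]{Ko1} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math.
Soc. 8 (1995).

\bibitem[Ko2]{Ko2} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties},
Springer, 1996.

\bibitem[K+]{K+} J.~Koll\'ar et al., \emph{Flips and Abundance for Algebraic
Threefolds}, Ast\'erisque 211 (1992).

\bibitem[La]{La} J.~M.~Landsberg, \emph{Lines on projective varieties},
arXiv:math/0111039.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry II},
Springer, 2004.

\bibitem[Pu1]{Pu1} A.~V.~Pukhlikov, \emph{Birational automorphisms of Fano
hypersurfaces}, Invent. Math. 134 (1998).

\bibitem[Pu2]{Pu2} A.~V.~Pukhlikov, \emph{Birational geometry of Fano
hypersurfaces of index two}, arXiv:1310.2572.

\bibitem[Yu]{Yu} C.~Yu, \emph{Dimensions of Fano schemes of lines on
hypersurfaces}, arXiv:2610.38812.

\bibitem[Zha]{Zha} S.~Zhang, \emph{Positive line bundles on arithmetic
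varieties}, J. Amer. Math. Soc. 8 (1995).

\bibitem[Zhu]{Zhu} Z.~Zhuang, \emph{Birational superrigidity and K-stability of
Fano complete intersections of index 1}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
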